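# Solving Sparse Linear Programs Faster than Matrix Multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm for linear programs with $N$ variables and constraints and $S\ge N$ nonzero coefficients. For polynomially bounded data and solutions, it reaches accuracy $1/\mathrm{poly}(N)$ in $\tilde O(NS)$ arithmetic operations. When $S\le N^{\omega-1}$, where $\omega$ is the matrix multiplication exponent, it can instead be run in $\tilde O(N^2S^{(\omega-2)/(\omega-1)})$ bit operations. The dependence on the accuracy is polylogarithmic.

For $S=\tilde O(N)$ these bounds are $\tilde O(N^2)$ and $N^{11/5+o(1)}$. Previous algorithms take at least $N^{\omega}$, currently $N^{9/4+o(1)}$. In both models our bound matches, up to logarithmic factors, the best known bound for solving one sparse linear system.

The algorithm maintains no inverse. Each constant-factor decrease of the duality gap is obtained from one matrix game, which we solve in nearly quadratic time from an arbitrary factorization of its payoff matrix. We compute such a factorization without ever forming the matrix.

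## 1 Introduction

For $A\in\mathbb R^{m\times n}$, $b\in\mathbb R^m$ and $c\in\mathbb R^n$, consider the dual pair of linear programs
$$\mathrm{OPT}=\min_{x\ge0:\ Ax\ge b}c^\top x=\max_{y\ge0:\ A^\top y\le c}b^\top y. \tag{1.1}$$
Write $N=m+n+1$ and $S=\mathrm{nnz}(A)+N$.

A linear system is a special case of (1.1), and a long line of work has tried to make the general case equally cheap. For dense square matrices, Cohen, Lee and Song [CLS19] brought the cost down to that of matrix multiplication.

Sparse linear systems can be solved faster than that. Conjugate gradient takes $O(NS)$ arithmetic operations [HS52], and Peng and Vempala [PV21] went below $N^\omega$ in bit complexity. To our knowledge, neither gain has been extended to linear programming. An interior point method solves about $\sqrt N$ different systems, and the known ways of sharing work between them use dense matrices.

In this paper we extend both gains. Up to logarithmic factors, we solve a sparse linear program within the best known bounds for one sparse linear system.

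### 1.1 Previous Work

Renegar's method [Ren88] uses $\tilde O(\sqrt N)$ linear system solves per digit of accuracy. Lee and Sidford [LS19] reduced this to $\tilde O(\sqrt{\operatorname{rank}A})$. For tall programs, their method led to running times $\tilde O(\sqrt n\,(S+n^2))$ [LS15] and $\tilde O(mn+n^{2.5})$ [BLSS20, BLL+21]. When $m$ and $n$ are comparable, these bounds are at least $N^{2.5}$, as is Vaidya's [Vai89].

In that regime the fastest methods maintain a dense inverse by fast matrix multiplication [CLS19, Bra20, JSWZ21]. Ghadiri, Peng and Vempala [GPV23] analyzed the bit complexity of this approach. It does not benefit from sparsity. The same authors [GPV21] used sparse solvers to go below $N^\omega$ for $\ell_p$ regression, but not for $p\in\{1,\infty\}$, the cases that contain linear programming.

The table lists costs for $S=\tilde O(N)$, without subpolynomial factors. Here $\alpha$ is the dual exponent of matrix multiplication.

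| Year | Authors | Problem | Cost | Operations |
|---|---|---|---|---|
| 1952 | Hestenes, Stiefel [HS52] | linear system | $N^2$ | arithmetic |
| 2021 | Peng, Vempala [PV21] | linear system | $N^{(5\omega-4)/(\omega+1)}$ | bit |
| 2022 | Nie [Nie22] | linear system | $N^{2+(\omega-2)/(\omega-1)}$ | bit |
| 1989 | Vaidya [Vai89] | linear program | $N^{2.5}$ | arithmetic |
| 2019 | Cohen, Lee, Song [CLS19] | linear program | $N^\omega+N^{2.5-\alpha/2}+N^{2+1/6}$ | arithmetic |
| 2021 | Jiang et al. [JSWZ21] | linear program | $N^\omega+N^{2.5-\alpha/2}+N^{2+1/18}$ | arithmetic |
| | This paper | linear program | $N^2$ | arithmetic |
| | This paper | linear program | $N^{2+(\omega-2)/(\omega-1)}$ | bit |

The current bound on the matrix multiplication exponent is $9/4$ [OAI26, Pas26].

### 1.2 Our Results

We assume we are given $W\ge2$ that bounds the absolute values of the entries of $A,b,c$, and also bounds $\|x^*\|_1+\|y^*\|_1$ for some optimal pair. For $\epsilon\in(0,1)$ let $\Lambda=\log(NW/\epsilon)$.

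**Theorem 1 (Linear Programming).** *There is a Las Vegas algorithm that outputs $x,y\ge0$ with*
$$Ax\ge b-\epsilon\mathbf 1,\qquad A^\top y\le c+\epsilon\mathbf 1,\qquad c^\top x\le\mathrm{OPT}+\epsilon,\qquad b^\top y\ge\mathrm{OPT}-\epsilon .$$
*It can be implemented with either of the following expected costs.*

*(a) $\tilde O(NS\Lambda)$ arithmetic operations.*

*(b) $\tilde O(N^2S^{(\omega-2)/(\omega-1)}\Lambda^2)$ bit operations, if $A,b,c$ are integral and $S\le N^{\omega-1}$.*

Part (a) uses no fast matrix multiplication. Like the conjugate gradient bound, it relies on exact arithmetic. Part (b) accounts for all rounding. For every $\omega>2$, both bounds are polynomially below $N^\omega$ whenever $S\le N^{\omega-1-\Omega(1)}$.

A polynomial improvement to either bound for $S=\tilde O(N)$ would improve the best known sparse linear system solver. Our bounds depend on $m+n$, so the methods of [LS15, BLSS20] remain faster for very tall programs.

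**Theorem 2 (Multicommodity Flow).** *Consider a directed graph with $|E|$ edges, integer capacities at most $W$, and $k$ source–sink pairs. We can find a multicommodity flow whose total value is at least the maximum minus $\epsilon$, and which violates each constraint by at most $\epsilon$. Up to factors polylogarithmic in $W/\epsilon$, this takes $\tilde O((k|E|)^2)$ arithmetic operations or $(k|E|)^{11/5+o(1)}$ bit operations in expectation.*

On sparse graphs with constant $k$, the previous bound is $\tilde O(|V|^\omega)$ [BZ23, CLS19].

The linear algebra behind these results is the following theorem. It produces two factors of a sparse inverse, at less than the known cost of multiplying them.

**Theorem 3 (Factored Inverse).** *Let $\Lambda\ge\log N$, and let $H\in\mathbb R^{N\times N}$ be symmetric with spectrum in $[2^{-\Lambda},2^{\Lambda}]$. Suppose $H$ is given as a sum of $O(1)$ products of $O(1)$ matrices with $O(S)$ nonzeros each, where $S\ge N$. With probability at least $1/2$ we can compute $U,V\in\mathbb R^{N\times r}$ with $r=\tilde O(N)$ and $\|UV^\top-H^{-1}\|\le2^{-\Lambda}$, at either of the following costs.*

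*(a) $\tilde O(NS)$ arithmetic operations.*

*(b) $\tilde O((NSk+N^\omega k^{2-\omega})\Lambda)$ bit operations, for any integer $1\le k\le2N^{1/3}$, if the input consists of $O(\Lambda)$-bit numbers. The entries of $U,V$ are then $\tilde O(k\Lambda)$-bit numbers.*

### 1.3 Geometric Motivation

Rescale a point near the central path so that its coordinates and slacks are at least one. Every point with a smaller duality gap then lies in an $\ell_1$ ball of radius $\tilde O(N)$. Violations of size $1/\mathrm{polylog}(N)$ in $\ell_\infty$ can be repaired by mixing with the current point. Shrinking the gap is therefore a matrix game with relative accuracy about $1/N$, and after preconditioning its payoff matrix has spectral norm $O(1)$.

The coordinate methods of Carmon, Jin, Sidford and Tian [CJST20] solve such a game in $\tilde O(N^2)$ time when the entries of the matrix are available. We will have only a factorization, from which one entry costs $\tilde O(N)$ operations. So we can afford $\tilde O(N)$ vector operations in total, over $\tilde O(N)$ steps.

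Our solver is an optimistic mirror descent method [RS13]. It uses anchors and samples from differences, as in variance reduction for games [CJST19, AM22], but it keeps an anchor at every dyadic time scale. The anchors force the divergence accumulated over $2^j$ steps to be $\tilde O(2^j)$ on average. The change in the gradient over those steps can then be estimated from $\tilde O(2^j)$ rows of the factors.

We locate those rows with sketches and verify them exactly, following [BLSS20]. The regularizer combines entropy with the logarithmic barrier, as in [BCL18].

### 1.4 Factoring the Inverse

In exact arithmetic, one run of conjugate gradient produces an $H$-orthogonal basis, and this basis is already a factorization of $H^{-1}$.

For bit complexity we use a block Krylov space of depth $k$, following [EGG+07, PV21, Nie22]. Over finite fields, the structure of its Gram matrix gives fast algorithms for explicit inverses [EGG+07, CK22]. Over the reals the numbers have about $k$ times as many bits, which makes the last dense product of those algorithms too expensive.

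We never perform that product. The factors may have huge entries that cancel, but our game solver pays for this only through the word length.

We give self-contained proofs of the two facts needed about the Krylov space. The conditioning bound (Lemma 9) is an overcomplete analogue of the bounds in [PV21, Nie22], proved here by Jensen's inequality for polynomials. The structured solver (Lemma 11) is the divide-and-conquer method of [Mor80, BA80] in Cauchy-like form [OP98], with an error analysis in the spirit of [PV21].

### 1.5 Paper Organization

Section 2 fixes notation. Section 3 solves games in factored form. Section 4 proves Theorem 3. Section 5 combines the two and proves Theorems 1 and 2.

## 2 Notation

**Vectors and Matrices:** Scalar functions act on vectors coordinatewise. We write $\|\cdot\|$ for the Euclidean and spectral norms and $M^*$ for the conjugate transpose.

**Models:** The arithmetic model counts $+,-,\times,\div$, comparisons of real numbers, and random bits. An *$\ell$-bit number* is a multiple of $2^{-\ell}$ of absolute value at most $2^\ell$, or a complex number with two such parts. An operation on such numbers costs $\tilde O(\ell)$ bit operations.

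**Matrix Multiplication:** We fix $\omega\in(2,5/2]$ such that $s\times s$ matrices of $\ell$-bit numbers can be multiplied in $\tilde O(s^\omega\ell)$ bit operations. Every $\omega>9/4$ in this range qualifies [OAI26, Pas26].

**Misc:** $C$ denotes a sufficiently large absolute constant. $\tilde O$ hides factors polylogarithmic in $N$ and $\Lambda$. In Section 3 it hides factors polylogarithmic in $Z/(\delta\lambda)$.

## 3 Games in Factored Form

Define
$$\sigma(t)=\begin{cases}e^t&t\ge0\\ 1/(1-t)&t\le0\end{cases}\qquad \rho(u)=\begin{cases}u\log u-u+1&u\ge1\\ u-1-\log u&0<u\le1\end{cases}$$
and $R(z)=\sum_i\rho(z_i)$. Then $z=\sigma(\theta)$ if and only if $\theta=\nabla R(z)$. The main result of this section is the following.

**Theorem 4 (Factored Games).** *Let $G\in\mathbb R^{N\times N}$ be skew-symmetric with rows of norm at most $1$. Let $Z\ge N$, $\|g\|_\infty\le Z$ and $\lambda,\delta\in(0,1/2)$, and put $F(z)=Gz+g$. Suppose $z^*=\sigma(\theta^*)$ satisfies*
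$$F(z^*)+\lambda\theta^*=0\qquad\text{and}\qquad R(z^*)\le Z.$$
*Suppose we are given $U,V\in\mathbb R^{N\times r}$ and $\tilde g$ such that all entries of $UV^\top-G$ and $\tilde g-g$ are at most $(\delta\lambda/Z)^C$ in absolute value.*

*Then, with probability at least $1/2$, we can compute $z$ with $\|\log z-\log z^*\|_\infty\le\delta$ in $\tilde O((N+r)Z/\lambda)$ arithmetic operations. If the input consists of $\ell$-bit numbers and $\ell\ge\log(rZ/(\delta\lambda))$, all operations are on $O(\ell)$-bit numbers.*

### 3.1 Preliminaries

The function $\sigma$ is convex, $(\log\sigma)'=\min\{1,\sigma\}$, and $\rho''(u)=\max\{1/u,1/u^2\}$. Let
$$D(z,z')=R(z)-R(z')-\langle\nabla R(z'),z-z'\rangle,$$
$$\Delta(z,z')=\|\sqrt z-\sqrt{z'}\|^2+\sum_i\min\{1,\log^2(z_i/z_i')\}.$$
Note that $\sqrt\Delta$ is a metric. The *mirror mean* of the points $\sigma(\theta_1),\dots,\sigma(\theta_k)$ is $\sigma(\frac1k\sum_t\theta_t)$.

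**Lemma 5.** *For positive vectors the following hold.*

*(a) $\Delta(z,z')\le4D(z,z')$.*

*(b) $\|z-z'\|_1^2\le2(\|z\|_1+\|z'\|_1)D(z,z')$. Each of $\|z\|_1,\|z'\|_1$ is at most twice the other plus $2D(z,z')$.*

*(c) If $\|v\|_\infty\le1$ then $\langle v,z-z'\rangle\le D(z,z')+\sum_iz_i'v_i^2$.*

*(d) If $\bar z$ is the mirror mean of $z_1,\dots,z_k$, then $\frac1k\sum_tD(u,z_t)=D(u,\bar z)+\frac1k\sum_tD(\bar z,z_t)$.*

*Proof.* Let $f=\log(z/z')$. Since $\rho''\ge1/u$,
$$D(z,z')\ge\mathrm{KL}:=\sum_i(z_if_i-z_i+z_i')\ge\|\sqrt z-\sqrt{z'}\|^2.$$
Since $\rho''\ge1/u^2$, also $D(z,z')\ge\sum_i(e^{f_i}-1-f_i)\ge\sum_i\min\{1,f_i^2\}/e$. This gives (a). Part (b) follows from the first bound by Cauchy–Schwarz and the triangle inequality.

For (c), use $\langle v,z\rangle\le\mathrm{KL}+\sum_iz_i'(e^{v_i}-1)$ and $e^t\le1+t+t^2$ for $|t|\le1$. For (d), average the identity $D(u,\sigma(\theta))=R(u)+R^*(\theta)-\langle u,\theta\rangle$, where $R^*$ is the convex conjugate. ∎

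Since $D(z^*,\mathbf 1)=R(z^*)\le Z$, part (b) gives $\|z^*\|_1\le4Z$.

### 3.2 Sampling a Difference

Let $P=[U,\tilde g]$. We store each vector $\theta$ implicitly as $Py$ with $y\in\mathbb R^{r+1}$, so that one coordinate of $\theta$ costs $O(r)$ operations.

Fix $J\ge1$. A *query* consists of two such vectors $\theta,\theta'$, parameters $\tau>0$ and $\pi_0\in(0,1]$, and an explicit *estimate* $\hat z$ that is within a factor $e$ of $z'=\sigma(\theta')$ in every coordinate. Write $z=\sigma(\theta)$ and $\Delta=\Delta(z,z')$.

Let $\gamma_i$ be the largest power of two not exceeding $\sqrt{\max\{1,\hat z_i\}}\cdot\min\{1,\hat z_i\}$, and let $\xi_i=\gamma_i(\theta_i-\theta_i')$. Call $i$ *flagged* if $|\xi_i|>1/(15J)$. Put $\pi_i=1$ for flagged $i$. For the other coordinates, let $\pi_i$ be
$$\min\{1,\ \pi_0+10^4\hat z_i\xi_i^2/\tau^2\}$$
rounded up to a power of two. The *answer* $s$ has independent coordinates: $s_i=(z_i-z_i')/\pi_i$ with probability $\pi_i$, and $s_i=0$ otherwise.

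**Lemma 6.** *(a) If $i$ is not flagged then $|\log(z_i/z_i')|\le1/J$.*

*(b) $\mathbb Es=z-z'$, $\operatorname{Var}s_i\le\tau^2$ and $|s_i-\mathbb Es_i|\le\tau/\sqrt{\pi_0}$.*

*(c) $\xi$ is the sum of a vector with at most $\Delta$ nonzeros and a vector of squared norm $O(\Delta)$, with disjoint supports.*

*Proof.* Let $f_i=|\log(z_i/z_i')|$. If $f_i\le1$, then $(\log\sigma)'$ is within a factor $e^2$ of $\min\{1,\hat z_i\}$ between $\theta_i'$ and $\theta_i$. Hence
$$|\xi_i|\ \text{ is within a factor }2e^2<15\text{ of }\ \sqrt{\max\{1,\hat z_i\}}\,f_i. \tag{3.1}$$
If $f_i>1$, apply (3.1) at the intermediate point where the log-ratio is $1$. This shows $|\xi_i|>1/15$. So every unflagged $i$ satisfies (3.1), which proves (a).

For unflagged $i$ it also follows that $|z_i-z_i'|\le2z_i'f_i\le100\sqrt{\hat z_i}\,|\xi_i|$. Thus $(z_i-z_i')^2\le\tau^2\pi_i$ whenever $\pi_i<1$, which proves (b).

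At most $\Delta$ coordinates have $f_i>1$. For the others, (3.1) gives $\xi_i^2=O(f_i^2+(\sqrt{z_i}-\sqrt{z_i'})^2)$. This proves (c). ∎

**Lemma 7.** *There is a data structure storing $\hat z$ that is built in $\tilde O(Nr)$ operations and changes one entry of $\hat z$ in $\tilde O(r)$ operations. It answers a query, and lists its flagged coordinates, in*
$$\tilde O\Big(N+r\big(1+N\pi_0+J^2\Delta+\sqrt{\|\hat z\|_1\Delta}/\tau\big)\Big)$$
*operations. These guarantees hold with probability $1-(\delta\lambda/Z)^C$ for polynomially many operations, even if they depend on earlier answers and flagged sets.*

*Proof.* For each power of two $k<N$, keep $\tilde O(1)$ independent CountSketch matrices $\Phi$ with $k$ rows [CCF02]. Each column of $\Phi$ has one random sign in a random row. Maintain the products $\Phi\,\mathrm{Diag}(\gamma)P$. Then $\Phi\xi$ costs $O(kr)$ operations.

Let $\bar\xi_i$ be the upper quartile, over the repetitions, of the absolute value of the bucket containing $i$. By symmetry of the signs, each of these values is at least $|\xi_i|$ with probability at least $1/2$.

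Suppose $k\ge16\Delta$. With probability at least $7/8$, the bucket contains no other coordinate of the sparse part in Lemma 6(c), and its remaining coordinates contribute $O(\sqrt{\Delta/k})$. So with high probability $\bar\xi_i\ge|\xi_i|$ for every $k$, and $\bar\xi_i\le|\xi_i|+O(\sqrt{\Delta/k})$ for $k\ge16\Delta$.

Let $\bar\pi_i\ge\pi_i$ be the probability obtained by using $\bar\xi_i$ in place of $|\xi_i|$. Double $k$ until $\sum_i\bar\pi_i\le k$; if $k$ reaches $N$, take $\bar\pi=\mathbf 1$. Draw uniform $u_i\in[0,1]$. Compute $\theta_i$ and $\theta_i'$ exactly whenever $u_i\le\bar\pi_i$, and keep $i$ if $u_i\le\pi_i$. With high probability, only $\tilde O(k)$ coordinates are computed.

For $k\ge CJ^2\Delta$, only $O(J^2\Delta)$ coordinates belong to the sparse part or have $\bar\xi_i>1/(15J)$. By $\min\{1,a^2\}\le|a|$ and Cauchy–Schwarz, the others contribute
$$O\Big(N\pi_0+\sqrt{\|\hat z\|_1\Delta}/\tau+\|\hat z\|_1\Delta/(k\tau^2)\Big)$$
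to $\sum_i\bar\pi_i$. So the doubling stops within the stated bound.

For adaptivity, consider the process that uses the same $u_i$ and evaluates every $\pi_i$ exactly. It is independent of the sketches, so the bounds on $\bar\xi$ hold for all of its queries with high probability. On that event the two processes coincide. ∎

### 3.3 The Anchored Iteration

Let $T=2^h$ be the least power of two with $\lambda T\ge2560J^2Z$, where $J=h+1$. Put
$$\alpha=640JZ,\qquad\alpha_j=2^{-j}\alpha,\qquad p=\frac1{C\log(Z/(\delta\lambda))}.$$

An *epoch* starts from $z_0=\sigma(\theta_0)$ and a bound $E\ge D(z^*,z_0)$, with $\delta^2/32\le E\le Z$. It computes $z_t=\sigma(\theta_t)$ for $t=1,\dots,T$. We set $\theta_{-1}=\theta_0$.

For each level $j=0,\dots,h$, split $\{1,\dots,T\}$ into blocks of length $2^j$. The level-$j$ *anchor* $z_t^j=\sigma(\theta_t^j)$ is the mirror mean of the iterates in the block preceding the one that contains $t$. In the first block it is $z_0$. Thus $z_t^0=z_{t-1}$ and $z_t^h=z_0$.

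A level-$j$ query uses $\pi_0=2^j/T$ and $\tau_j^2=p^2ZE/(2^{j+1}T)$.

> **Algorithm 1: $\mathtt{epoch}(\theta_0,E)$**
>
> Compute $\hat z^h=z_0$. For $t=1,\dots,T$:
>
> 1. For $j=h-1,\dots,0$, if a level-$j$ block starts at $t$, make the level-$j$ query $(\theta_t^j,\theta_t^{j+1})$ with estimate $\hat z^{j+1}$. Call its answer $s^j$. Let $\hat z^j$ equal $z_t^j$ on the flagged coordinates and $\hat z^{j+1}$ elsewhere.
> 2. Make the level-$0$ query $(\theta_{t-2},\theta_{t-1})$ with estimate $\hat z^0$. Call its answer $s'$.
> 3. With $\hat F_t=F\big(z_0+\sum_{j<h}s^j-s'\big)$, compute $\theta_t$ satisfying
> $$\lambda\theta_t+\sum_{j=0}^h\alpha_j(\theta_t-\theta_t^j)+\hat F_t=\nu_t,\qquad\|\nu_t\|_\infty\le E/T.\tag{3.2}$$
>
> **Output:** the mirror mean of $z_1,\dots,z_T$.

By Lemma 6(a), $\hat z^j$ is within a factor $e^{(h-j)/J}$ of $z^j_t$. So all estimates are valid, with room for small errors in evaluating $\sigma$.

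**Precision.** Step 3 updates the coefficient vector of $\theta_t$, using $V^\top z_0$ and the vectors $V^\top s$. The term $\nu_t$ absorbs three errors:

- replacing $G,g$ by $UV^\top,\tilde g$;
- evaluating $\sigma$ with relative error $(\delta\lambda/Z)^C$;
- rounding the coefficient vector to $O(\ell)$ bits.

As long as the earlier iterates have $\ell_1$ norm at most $14JZ$, the entries of the answers are $O(JZT)$, so these errors total at most $E/T$. The analysis uses (3.2) only at such times. The vectors $\theta=Py$, their block means and the sketches are exact. The algorithm aborts if it exceeds its time or word length budget.

### 3.4 Convergence

**Lemma 8.** *With probability at least $1-p$, the output $\bar z$ of an epoch satisfies $D(z^*,\bar z)\le E/2$, all iterates and anchors have $\ell_1$ norm at most $14JZ$, and the values $\Delta$ of all queries sum to $O(JE)$.*

*Proof.* Let $d_t=z_t-z_{t-1}$, with $d_0=0$. Since $z_{t-1}-z_0=\sum_{j<h}(z_t^j-z_t^{j+1})$,
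$$F(z_t)-\hat F_t=G(d_t-d_{t-1})+\sum_{j<h}\zeta_t^j.$$
Here $\zeta_t^j=G(z_t^j-z_t^{j+1}-s^j)$, and $\zeta_t^0$ also includes $G(s'+d_{t-1})$. Each $\zeta^j_t$ is constant on level-$j$ blocks.

Subtract $\lambda\theta^*+F(z^*)=0$ from (3.2) and take the inner product with $z_t-z^*$. Skew-symmetry and the three-point identity give
$$\lambda D(z^*,z_t)+\sum_j\alpha_j\big[D(z^*,z_t)-D(z^*,z_t^j)+D(z_t,z_t^j)\big]\le\Big\langle G(d_t-d_{t-1})+\sum_{j<h}\zeta_t^j+\nu_t,\ z_t-z^*\Big\rangle.\tag{3.3}$$

Call $t$ *regular* if $D(z^*,z_{t'})\le3JE$ for all $t'<t$. By Lemma 5(b,d), at a regular time every earlier iterate and every anchor $a$ satisfies
$$\|a\|_1\le14JZ,\qquad\|a-z^*\|_1^2\le108J^2ZE.\tag{3.4}$$

**The noise.** Let $\zeta_B$ and $a_B$ be the noise and the anchor of a level-$j$ block $B$. Condition on everything before $B$. By Lemma 6(b), each coordinate of $\zeta_B$ is a sum of independent mean-zero terms. Each term is at most $pZ2^{-j}$ in absolute value, and their total variance is at most
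$$p^2ZE/(2^jT)\le(pZ2^{-j})^2.$$
By Bernstein's inequality, $\|\zeta_B\|_\infty\le Z2^{-j}$ for all blocks, except with probability $4NTe^{-1/(3p)}\le p/2$.

Summing only over blocks that start at regular times, define
$$Y=\sum_{j<h}\sum_B\frac{4^{j+1}}\alpha\sum_ia_{B,i}\zeta_{B,i}^2,\qquad X_j=\max_{B'}\Big|\sum_{B\le B'}2^j\langle\zeta_B,a_B-z^*\rangle\Big|,$$
where the sum in $X_j$ is over level-$j$ blocks. By (3.4), $\mathbb EY\le Jp^2ZE$.

The sum in $X_j$ is a martingale, and $\mathbb E\langle\zeta,v\rangle^2\le\|v\|_1^2\max_i\mathbb E\zeta_i^2$. Doob's inequality and (3.4) give $\mathbb EX_j\le21JpZE$. By Markov's inequality, $Y+\sum_jX_j\le J\alpha E/2$ except with probability $p/2$. Assume from now on that both noise bounds hold.

**The induction.** Let $t'$ be regular, and sum (3.3) over $t\le t'$.

By (3.4), $\|\hat F_{t'}-\nu_{t'}\|_\infty\le\alpha$. So by (3.2), $\theta_{t'}$ is within $\ell_\infty$ distance $1$ of a convex combination of $0$ and the $\theta^j_{t'}$. As $\sigma$ is convex and $\log\sigma$ is $1$-Lipschitz, $\|z_{t'}\|_1\le40JZ$.

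Summation by parts, $|G_{ik}|\le1$ and Lemma 5(b) now give
$$\sum_t\langle G(d_t-d_{t-1}),z_t-z^*\rangle=\langle Gd_{t'},z_{t'}-z^*\rangle-\sum_t\langle Gd_{t-1},d_t\rangle\le\frac\alpha8D(z^*,z_{t'})+\frac\alpha4\sum_tD(z_t,z_t^0).$$

For the noise terms, split $z_t-z^*=(z_t-z_t^j)+(z_t^j-z^*)$. By Lemma 5(c),
$$\langle\zeta_t^j,z_t-z_t^j\rangle\le\frac{\alpha_j}4D(z_t,z_t^j)+\frac4{\alpha_j}\sum_iz^j_{t,i}(\zeta^j_{t,i})^2,$$
and the last terms sum to at most $Y$. The partial sums of $\langle\zeta^j_t,z^j_t-z^*\rangle$ are linear within each block, so they are at most $X_j$. The terms $\nu_t$ contribute at most $44JZE\le J\alpha E/2$.

On the left of (3.3), let $\bar z_t^j$ be the mirror mean of the level-$j$ block containing $t$. By Lemma 5(d), the sum of $\alpha_j[D(z^*,z_t)-D(z^*,z_t^j)]$ telescopes over complete blocks. It is at least
$$-\alpha E+\alpha_j\sum_{t\text{ in complete blocks}}D(\bar z_t^j,z_t).$$
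For $j=0$ it is at least $\alpha D(z^*,z_{t'})-\alpha E$. Altogether,
$$\frac{7\alpha}8D(z^*,z_{t'})+\lambda\sum_tD(z^*,z_t)+\sum_j\alpha_j\Big[\frac12\sum_tD(z_t,z_t^j)+\sum_{t\text{ in complete blocks}}D(\bar z_t^j,z_t)\Big]\le2J\alpha E.\tag{3.5}$$
In particular $D(z^*,z_{t'})\le3JE$, so $t'+1$ is regular.

**The conclusions.** Take $t'=T$ in (3.5). By Lemma 5(d), $D(z^*,\bar z)\le2J\alpha E/(\lambda T)\le E/2$. Moreover,
$$\sum_j2^{-j}\sum_t\big[D(z_t,z_t^j)+D(\bar z_t^j,z_t)\big]\le4JE.\tag{3.6}$$

Consider a level-$j$ query of Step 1. In the first block it has $\Delta=0$. Otherwise let $t$ lie in the preceding block. The query compares $\bar z_t^j$ with either $z_t^{j+1}$ or $\bar z_t^{j+1}$. By Lemma 5(a) and the triangle inequality through $z_t$,
$$\Delta\le8\big[D(\bar z_t^j,z_t)+D(z_t,z_t^{j+1})+D(\bar z_t^{j+1},z_t)\big].$$
Average over the $2^j$ choices of $t$, sum over the queries, and apply (3.6). The queries of Step 2 are bounded directly by the level-$0$ terms of (3.6). ∎

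### 3.5 Running Time

*Proof of Theorem 4.* Start from $\theta=0$ and $E=Z$. Run epochs, halving $E$ each time, until $E\le\delta^2/16$. By the choice of $p$, all epochs succeed with probability at least $3/4$. Lemma 5(a) then gives the required accuracy.

Keep one structure of Lemma 7 for each $\hat z^j$. When $\hat z^j$ is recomputed, it changes only on coordinates flagged by a query that is being made or replaced at that time. A query flags $O(J^2\Delta)$ coordinates, by Lemma 6(c). So an epoch makes $\tilde O(Z)$ updates in total.

There are at most $2T/2^j$ queries of level $j$. Their terms $N\pi_0$ sum to $O(N)$, and their terms $J^2\Delta$ sum to $\tilde O(Z)$. By Cauchy–Schwarz and Lemma 8,
$$\sum\frac{\sqrt{\|\hat z\|_1\Delta}}{\tau_j}=O\Big(\frac{\sqrt{JZ\cdot(T/2^j)\cdot JE}}{\tau_j}\Big)=O(JT/p).$$
Hence an epoch takes $\tilde O(T(N+r))$ operations, and $T=\tilde O(Z/\lambda)$. ∎

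## 4 Factoring a Sparse Inverse

Here we prove Theorem 3. Rescale $H$ by a power of two so that its spectrum lies in $[2^{-O(\Lambda)},1/2]$. It suffices to reach error $2^{-O(\Lambda)}$ for any prescribed constant in the exponent. We may therefore add to $H$ a diagonal matrix with entries in $[0,\kappa]$, for a suitably small $\kappa=2^{-O(\Lambda)}$. We continue to call the sum $H$.

### 4.1 Exact Arithmetic

*Proof of Theorem 3(a).* Choose the diagonal entries $\kappa t_i$ and a vector $v$, with $t_i$ and $v_i$ uniform on a grid of at least $10N^2$ points in $[0,1]$. The determinant $\det[v,Hv,\dots,H^{N-1}v]$ is a polynomial in $(t,v)$ of degree at most $N^2$. Its top-degree part is a multiple of $\prod_iv_i\prod_{i<j}(t_j-t_i)$, so it is not identically zero. By the Schwartz–Zippel lemma it is nonzero with probability at least $0.9$.

In that case the Lanczos recurrence, started with $p_1=v$ and without the last term for $j=1$,
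$$p_{j+1}=Hp_j-\frac{p_j^\top H^2p_j}{p_j^\top Hp_j}\,p_j-\frac{p_j^\top Hp_j}{p_{j-1}^\top Hp_{j-1}}\,p_{j-1},$$
produces an $H$-orthogonal basis $p_1,\dots,p_N$ in $O(NS)$ operations. Then $H^{-1}=\sum_jp_jp_j^\top/(p_j^\top Hp_j)$. ∎

### 4.2 Conditioning of the Krylov Matrix

For part (b) we use Minami's estimate [Min96], in the generality of [CGK09]. Let $H_0$ be any real symmetric $N\times N$ matrix, and add independent diagonal entries of density at most $1/\kappa$. Then an interval $I$ contains two or more eigenvalues with probability $O((N|I|/\kappa)^2)$.

Take the diagonal entries uniform in $[0,\kappa]$, and cover $[0,1]$ by overlapping intervals. With probability at least $0.99$, the eigenvalues of $H$ are pairwise at least $\gamma=2^{-O(\Lambda)}$ apart. This remains true after rounding the diagonal to $O(\Lambda)$ bits.

For a matrix $\Omega$ with $N$ rows, let $K(\Omega)=[\Omega,H\Omega,\dots,H^{k-1}\Omega]$.

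**Lemma 9.** *We can sample a complex matrix $\Omega$ with $\tilde O(N/k)$ columns, $\tilde O(N)$ nonzeros and $\tilde O(k\Lambda)$-bit entries such that $K(\Omega)K(\Omega)^*\succeq2^{-\tilde O(k\Lambda)}I$ with probability at least $0.9$.*

The matrix consists of independent *batches* of $s_0=\lceil2N/k\rceil$ columns. To draw a batch, start from $\Omega_0=0$ and set $\Omega_{t+1}=\Omega_t+\phi\,e_ie_c^\top$. Here $i\in[N]$, $c\in[s_0]$ and the complex number $\phi$ of modulus $1$ are fresh and uniform. Output $\Omega_t$ for a uniform $t\in\{0,\dots,192N-1\}$.

Let $\varepsilon=(\gamma/N)^{Ck}$. Note that $\varepsilon+\|K(\Omega_t)\|^2\le1/\varepsilon$.

**Lemma 10.** *Let $O\in\mathbb C^{N\times w}$ have orthonormal columns, with $w\ge8k$. For a random batch $\Omega$, with probability at least $1/2$, fewer than $w/2$ singular values of $O^*K(\Omega)$ are at most $\sqrt\varepsilon$.*

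*Proof.* Let $K_t=O^*K(\Omega_t)$, $L_t=[\sqrt\varepsilon I,K_t]$ and $\Psi_t=\log\det(L_tL_t^*)$. Then $|\Psi_t|\le w\log(1/\varepsilon)$.

Fix $\Omega_t$, $i$ and $c$. For any matrix $Y$ with $w$ orthonormal columns, $f(\phi)=\det(L_{t+1}Y)$ is a polynomial in $\phi$, and $\Psi_{t+1}\ge\log|f(\phi)|^2$. Jensen's inequality states that $\mathbb E_\phi\log|f(\phi)|\ge\log|f(0)|$. Taking for $Y$ the right singular vectors of $L_t$ gives $\mathbb E_\phi\Psi_{t+1}\ge\Psi_t$.

Call $t$ *deficient* if at least $w/2$ singular values of $K_t$ are at most $\sqrt\varepsilon$. We show that $\Psi$ then has a positive drift. Let $\mathcal X\subseteq\mathbb C^N$ be spanned by the vectors $Ox$, where $x$ ranges over the corresponding left singular vectors.

*Choice of $c$.* The projector onto $\ker K_t$ has trace at least $ks_0/2$. So for at least a third of the indices $c$, its diagonal block on the $k$ columns generated by column $c$ has trace at least $k/4$. For such $c$ there is a unit vector $u\in\ker K_t$ whose $k$ coordinates in this block have norm at least $1/2$. Read them as the coefficients of a polynomial $q$ of degree less than $k$. Then
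$$K_{t+1}u=\phi\,O^*q(H)e_i.$$

*Choice of $i$.* By Lagrange interpolation, among any $k$ eigenvalues of $H$ there is one at which $|q|\ge\sigma_0:=(\gamma/2)^k/(2k)$. So $\mathcal X$ has a subspace $\mathcal X'$ of dimension at least $w/2-k\ge w/4$ on which $\|q(H)^*x\|\ge\sigma_0\|x\|$.

The projector onto $q(H)^*\mathcal X'$ has trace at least $w/4$. So at least $w/8$ of its diagonal entries are at least $1/N$. For each such $i$, the projection of $q(H)e_i$ onto $\mathcal X$ has norm at least $\sigma_0/\sqrt N$. Hence one of the left singular vectors $x$ above satisfies $|x^*O^*q(H)e_i|\ge\sigma_0/N$.

*The gain.* Both choices succeed with probability at least $w/(24N)$. The vector $x$ is also a left singular vector of $L_t$, with singular value at most $\sqrt{2\varepsilon}$. In $Y$, replace the corresponding right singular vector by $(0,u)$, which is orthogonal to the others. Then $f(\phi)=\phi f_1(\phi)$ for a polynomial $f_1$ with
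$$|f_1(0)|^2\ge\det(L_tL_t^*)\,\frac{\sigma_0^2}{2\varepsilon N^2}\ge\det(L_tL_t^*)\,\varepsilon^{-1/2}.$$
Jensen's inequality applied to $f_1$ gives a gain of $\frac12\log(1/\varepsilon)$. Therefore
$$\mathbb E[\Psi_{t+1}-\Psi_t]\ge\Pr[t\text{ is deficient}]\cdot\frac w{48N}\log(1/\varepsilon).$$
The total increase is at most $2w\log(1/\varepsilon)$. So the probabilities of deficiency sum to at most $96N$. ∎

*Proof of Lemma 9.* We add batches one at a time. We maintain a subspace $\mathcal W$ and a number $\beta$ such that $\operatorname{dist}(x,\mathcal W)\le\beta\|K^*x\|$ for all $x$, where $K$ is the Krylov matrix of the batches so far. Initially $\mathcal W=\mathbb C^N$ and $\beta=0$.

While $\dim\mathcal W\ge8k$, apply Lemma 10 to $\mathcal W$ and the next batch, whose Krylov matrix we call $K'$. If it succeeds, let $\mathcal W'\subseteq\mathcal W$ be spanned by the singular vectors with small singular values. Write $x=x_1+x_2$ with $x_1\in\mathcal W$ and $x_2\perp\mathcal W$. Then
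$$\operatorname{dist}(x,\mathcal W')\le\|x_2\|+\big(\|K'^*x\|+\|K'\|\|x_2\|\big)/\sqrt\varepsilon.$$
So we may replace $\mathcal W$ by $\mathcal W'$ and $\beta$ by $3(\beta+1)/\varepsilon$. After $O(\log N)$ batches, $w=\dim\mathcal W<8k$ with probability at least $0.99$.

Finally, append a transposed CountSketch matrix $\Omega'$ with $s_1=10^5k^2=O(N/k)$ columns. For an orthonormal basis $O$ of $\mathcal W$, the standard second moment calculation [NN13] gives
$$\mathbb E\|O^*\Omega'\Omega'^*O-I\|_F^2\le2w^2/s_1.$$
So with probability at least $0.99$, all singular values of $O^*\Omega'$ exceed $1/2$. The same update then gives $\mathcal W=\{0\}$, with $\log\beta=\tilde O(k\Lambda)$. Rounding the phases to $\tilde O(k\Lambda)$ bits preserves the bound. ∎

### 4.3 Cauchy-like Systems

Let $X$ have block rows $X_1,\dots,X_k\in\mathbb C^{s\times2s}$, and let $\Sigma=\begin{pmatrix}0&I\\I&0\end{pmatrix}$. Define $\mathcal C(X)$ to be the block matrix with
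$$\mathcal C(X)_{jl}=\frac{X_j\Sigma X_l^*}{j+l}.$$
It is the unique solution $T$ of $DT+TD=X\Sigma X^*$, where $D=\mathrm{Diag}(1,\dots,k)\otimes I$. We use the same notation for any interval of block indices.

If $T\succ0$, multiplying this equation on both sides by $T^{-1}$, or by $[-T_{21}T_{11}^{-1},I]$ and its adjoint, gives
$$T^{-1}=\mathcal C(T^{-1}X),\qquad T_{22}-T_{21}T_{11}^{-1}T_{12}=\mathcal C\big(X_{(2)}-T_{21}T_{11}^{-1}X_{(1)}\big).\tag{4.1}$$
Here $X_{(1)}$ and $X_{(2)}$ are the two halves of $X$.

**Lemma 11.** *Suppose $\|X\|\le\Gamma$ and $T=\mathcal C(X)\succeq I/\Gamma$, where $\Gamma\ge8ks$. For $\ell\ge\log\Gamma$, we can compute $T^{-1}X$ to error $2^{-\ell}$ in $\tilde O((ks^\omega+k^2s^2)\ell)$ bit operations.*

*Proof.* Let $\mathcal S(X)=\mathcal C(X)^{-1}X$. By (4.1) and block elimination, $\mathcal S(X)=(Y_{(1)};Y_{(2)})$, where
$$Y'=\mathcal S(X_{(1)}),\quad X'=X_{(2)}-T_{21}Y',\quad Y_{(2)}=\mathcal S(X'),\quad Y_{(1)}=Y'-\mathcal C(Y')T_{12}Y_{(2)}.$$
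Each product here has the form $X_j\Sigma\sum_l(X_l^*M_l)/(j+l)$. It takes $O(k)$ products of $s\times s$ matrices and $O(k^2s^2)$ scalar operations. The whole recursion takes $O(k\log k)$ matrix products, $O(k^2s^2)$ scalar operations, and $k$ inversions of positive definite $s\times s$ matrices.

In exact arithmetic, the call on an interval $B$ receives $X_B-T_{BA}T_{AA}^{-1}X_A$, where $A$ is the set of indices before $B$. This input has norm at most $2\Gamma^4$. Its matrix is a Schur complement of a principal submatrix of $T$, so it is at least $I/\Gamma$.

Hence there is an absolute constant $c\ge1$ with the following property. Within distance $\Gamma^{-c}$ of the exact values, the map $\mathcal S$, the map $X\mapsto X'$ and the two update formulas are bounded by $\Gamma^c$ and are $\Gamma^c$-Lipschitz.

Evaluate each formula and each leaf to error $2^{-\ell'}$, where $\ell'=C\ell\log(2k)$. We claim that a call of height $t$, whose input $\tilde X$ is within $\Gamma^{-4c(t+1)}$ of its exact input, returns $\mathcal S(\tilde X)$ to error $\Gamma^{4ct}2^{-\ell'}$.

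Let $\eta=\Gamma^{4c(t-1)}2^{-\ell'}$. By induction, the first child has error at most $\eta$. So the computed $X'$ is within $2\Gamma^c\eta$ of the value determined by $\tilde X$, and hence within $\Gamma^{-4ct}$ of the second child's exact input. Induction and the Lipschitz bounds give errors at most $3\Gamma^{2c}\eta$ in $Y_{(2)}$ and $5\Gamma^{3c}\eta$ in $Y_{(1)}$. This proves the claim.

Each leaf takes $\tilde O(s^\omega\ell)$ bit operations, by recursive inversion with polylogarithmically more precision [DDH07]. ∎

### 4.4 Assembling the Factors

*Proof of Theorem 3(b).* Take $\Omega$ from Lemma 9, with $s=\tilde O(N/k)$ columns. Let $\Theta=\mathrm iH$, so that $\Theta^*=-\Theta$. Put
$$q(x)=\prod_{l=1}^k(l-x),\qquad q_j(x)=\frac{q(x)}{j-x},\qquad K_j=q_j(\Theta)\Omega,\qquad K=[K_1,\dots,K_k].$$
By interpolation at $1,\dots,k$, each monomial of degree less than $k$ is a combination of the $q_j$ with coefficients at most $k^k$. So Lemma 9 gives $KK^*\succeq2^{-\tilde O(k\Lambda)}I$.

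**The Gram matrix.** Let $C_0=(1/(j+l))_{j,l\le k}$. Cauchy's formula for its inverse gives $(2k)^{-2k-1}I\preceq C_0\preceq kI$. For a small enough $\varepsilon_0=2^{-\tilde O(k\Lambda)}$, put
$$T=K^*HK+\varepsilon_0\,C_0\otimes I.$$
With $M=H^{1/2}K$ we have
$$I\succeq MT^{-1}M^*\succeq M(M^*M+\varepsilon_0kI)^{-1}M^*\succeq\Big(1-\frac{\varepsilon_0k}{\lambda_{\min}(MM^*)}\Big)I.$$
So $KT^{-1}K^*$ approximates $H^{-1}$ to the required accuracy.

Let $b_j=K_j^*Hq(\Theta)\Omega+\frac{\varepsilon_0}2I$. Since $q(\Theta)\Omega=(j-\Theta)K_j=(l-\Theta)K_l$, we get $b_j+b_l^*=(j+l)T_{jl}$. Thus $T=\mathcal C(X)$ with $X_j=[b_j,I]$.

The $b_j$ are scalar combinations of the identity and the moments $\Omega^*H^t\Omega$ for $t\le2k$. Lemma 11 applies with $\log\Gamma=\tilde O(k\Lambda)$. It computes $T^{-1}X$, whose block rows we write as $[\beta_j,a_j]$.

**The factors.** Define the matrix polynomials
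$$\mathcal K(x,y)=\sum_{j,l}q_j(x)(T^{-1})_{jl}\,q_l(y),\qquad P(x)=\Big[\sum_jq_j(x)\beta_j-q(x)I,\ \ \sum_jq_j(x)a_j\Big]=\sum_{t=0}^kP_tx^t,$$
and let $P^*(y)=\sum_tP_t^*y^t$. By (4.1), $(j+l)(T^{-1})_{jl}=\beta_ja_l^*+a_j\beta_l^*$. Also $\sum_l(T^{-1})_{jl}=a_j$. Writing $x+y=(j+l)-(j-x)-(l-y)$ yields the Christoffel–Darboux identity
$$(x+y)\mathcal K(x,y)=P(x)\Sigma P^*(y).$$
In particular $P(-y)\Sigma P^*(y)=0$. Subtracting this and dividing by $x+y$ gives
$$\mathcal K(x,y)=\sum_{t=0}^{k-1}\Big(\sum_{t'>t}P_{t'}x^{t'-t-1}\Big)\Sigma\,(-y)^tP^*(y).$$

The matrix $KT^{-1}K^*$ is obtained from $\mathcal K$ by replacing each term $x^t\mathcal K_{tt'}y^{t'}$ with $\Theta^t\Omega\mathcal K_{tt'}\Omega^*(-\Theta)^{t'}$. Therefore
$$KT^{-1}K^*=\sum_{t=0}^{k-1}U_t\Sigma V_t^*,\qquad U_{k-1}=\Omega P_k,\quad U_{t-1}=\Theta U_t+\Omega P_t,\quad V_t=(-\Theta)^tU_{-1}.$$
This is a factorization with inner dimension $2sk=\tilde O(N)$. Taking real parts doubles the inner dimension.

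**The cost.** The factors are affine in $T^{-1}X$, with coefficients of size $2^{\tilde O(k\Lambda)}$. So precision $\ell=\tilde O(k\Lambda)$ suffices.

The moments and the recurrences take $O(sk)=\tilde O(N)$ products of $H$, $\Omega$ or $\Omega^*$ with vectors. The scalar combinations take $O(k^2s^2)=\tilde O(N^2)$ operations. Together these cost $\tilde O(NSk\Lambda)$ bit operations. Lemma 11 adds $\tilde O(N^\omega k^{2-\omega}\Lambda+N^2k\Lambda)$. ∎

## 5 Efficient Algorithms

### 5.1 Centering

Let $M\in\mathbb R^{N\times N}$ be skew-symmetric with $O(S)$ nonzeros, and let $q\in\mathbb R^N$. Suppose some $z^*\ge0$ has $s^*=Mz^*+q\ge0$ and $z^{*\top}s^*=0$.

Let $Q=2^{15}L^2$, where $L=\Theta(\log N)$ is a power of two. We take $L$ large enough to exceed the logarithms of the polynomially bounded quantities below.

**Definition 12.** Let $\mu$ be a power of four. A point $z>0$ is *$\mu$-central* if $s=Mz+q$ satisfies $z_is_i\ge2\mu$ for all $i$ and $z^\top s\le Q\mu N$.

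**Lemma 13.** *Let $z$ be $\mu$-central. Suppose that $\mu$ and the entries of $z,s$ lie between $2^{-O(\Lambda)}$ and $2^{O(\Lambda)}$, and that $\|M\|\le2^{O(\Lambda)}$. With probability at least $1/4$ we can compute a $(\mu/4)$-central point, using one call to Theorem 3 and $\tilde O(NS)$ further operations.*

*If $M,q,z$ consist of $O(\Lambda)$-bit numbers, these operations are on $\tilde O(k\Lambda)$-bit numbers, and the output is rounded to $O(\Lambda)$ bits.*

*Proof.* **Rescaling.** Choose a diagonal matrix $D$ of powers of two such that $x^0=D^{-1}z/\sqrt\mu$ and $y^0=Ds/\sqrt\mu$ are within a factor $2$ of each other in every coordinate. Then $\xi^0=(x^0,y^0)\ge\mathbf 1$.

Let $M'=DMD$. Call $\xi=(x,y)$ *consistent* if $y-y^0=M'(x-x^0)$. Put $\xi^\dagger=(y,x)$ and $\operatorname{gap}(\xi)=x^\top y$. We seek a positive consistent pair with $x_iy_i\ge1/2$ and gap at most $QN/4$.

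For consistent $\xi,\xi'$, skew-symmetry gives
$$\langle\xi,\xi'^\dagger\rangle=\operatorname{gap}(\xi)+\operatorname{gap}(\xi').\tag{5.1}$$
So the gap is affine on consistent pairs, and $\|\xi\|_1\le\operatorname{gap}(\xi)+QN$ for nonnegative ones. In particular $\|\xi^0\|_1\le2QN$. The rescaled solution $\xi^*=(x^*,y^*)$ has $\|\xi^*\|_1\le QN$.

Let $\Pi=(I+M')^{-1}$ and $B=[I-\Pi,-\Pi]=\Pi[M',-I]$. Direct calculation gives three facts.

- $BB^\top=I$, and $\xi$ is consistent if and only if $B(\xi-\xi^0)=0$.
- $B(-v,v)=-v$ for every $v$.
- The consistent pairs are exactly the pairs $\xi^0+(B^\top u)^\dagger$. The pair $(x,y)$ arises from $u=(y-y^0)-(x-x^0)$.

**The game.** Let $\eta=16L/Q$ and $\lambda=4/Q$, so that $\lambda=\eta/(4L)$. For $w=(\xi,u^+,u^-)\in\mathbb R^{4N}$, write $u=u^+-u^-$ and $E=B(\xi+3\eta\mathbf 1-\xi^0)$. Define
$$F(w)=\big(\xi^{0\dagger}+B^\top u-\eta\mathbf 1,\ \ \eta\mathbf 1-E,\ \ \eta\mathbf 1+E\big)=Gw+g.$$
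Then $G$ is skew-symmetric, $\|G\|\le2$ and $\|g\|_\infty\le3QN$.

Let $w^*=Q\sigma(\theta^*)$ solve $F(w^*)+\lambda\theta^*=0$. This is the saddle point condition for a bilinear function of $\xi$ and $(u^+,u^-)$, regularized by $\lambda QR(\cdot/Q)$ on each side. A solution exists because $R$ is strictly convex, grows superlinearly, and tends to infinity at the boundary of the orthant.

**A comparison point.** Let $\xi^\circ=(1-4\eta)\xi^*+4\eta\xi^0-3\eta\mathbf 1\ge\eta\mathbf 1$. Let $u$ correspond to the consistent pair $(1-\eta)\xi^*+\eta\xi^0$, so that $\|u\|_1\le3QN$. Take $u^\pm=\max\{\pm u,0\}+\mathbf 1$.

The resulting point $w^\circ$ has $E=0$, $F(w^\circ)\ge0$ and $\|w^\circ\|_1\le6QN$. By (5.1),
$$\langle w^\circ,F(w^\circ)\rangle\le(4\eta+\eta+4\eta)QN=9\eta QN.$$
Since $\rho(v)\le(v+1)|\log v|$, we also have $R(w^\circ/Q)\le10NL$. By convexity and skew-symmetry,
$$\lambda Q\big(R(w^*/Q)-R(w^\circ/Q)\big)\le\langle F(w^*),w^\circ-w^*\rangle=\langle F(w^\circ),w^\circ-w^*\rangle\le9\eta QN.$$
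Hence $R(w^*/Q)\le Z:=46NL$. It follows that $\|w^*\|_1\le4QZ$ and $\theta^*\le L\mathbf 1$, so $F(w^*)\ge-\frac\eta4\mathbf 1$.

Considering the two signs of $\theta_i^*$ separately gives
$$w_i^*\big(F_i(w^*)+\eta\big)\ge\lambda Q=4,\qquad w_i^*F_i(w^*)\le\lambda Q=4.$$

**Solving the game.** Apply Theorem 3 to $H=I+M'^\top M'$. Since $\Pi=(I-M')H^{-1}$, a further $\tilde O(NS)$ operations give factorizations of $\Pi$, $B$ and $G$. They have inner dimension $\tilde O(N)$ and error $2^{-C\Lambda}$.

Divide the equation for $w^*$ by $2Q$, and apply Theorem 4 to $w/Q$ with $\delta=N^{-C}$. In $\tilde O(N^2)$ operations we obtain $w>0$ with
$$F(w)\ge-\tfrac\eta2\mathbf 1,\qquad w_i(F_i(w)+\eta)\ge3,\qquad w_iF_i(w)\le5,\qquad\|w\|_1\le5QZ.\tag{5.2}$$

**The new point.** From this $w$ form
$$\hat\xi=\xi+3\eta\mathbf 1+(-E,E),\qquad\tilde\xi=\xi^0+(B^\top u)^\dagger,\qquad\xi'=(\hat\xi+\tilde\xi)/2.$$
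All three pairs are consistent. By (5.2), $\|E\|_\infty\le2\eta$, so $\xi+\eta\mathbf 1\le\hat\xi\le\xi+5\eta\mathbf 1$. The vector $\tilde\xi^\dagger$ is the first block of $F(w)+\eta\mathbf 1$, so $\tilde\xi\ge\frac\eta2\mathbf 1$. Therefore
$$x_i'y_i'\ge\hat x_i\tilde y_i/4\ge3/4.$$
By (5.1) and (5.2),
$$2\operatorname{gap}(\xi')=\langle\hat\xi,\tilde\xi^\dagger\rangle\le10N+5\eta QZ+5\eta\|\tilde\xi\|_1\le10N+5\eta QZ+5\eta\big(2\operatorname{gap}(\xi')+QN\big).$$
As $\eta\le1/10$, this gives $\operatorname{gap}(\xi')\le3770L^2N\le QN/8$.

The entries of $\xi'$ lie in $[\eta/2,2QN]$. Compute $x'$ from the factorization to error $2^{-O(\Lambda)}$, and output $\sqrt\mu Dx'$. The error in the implied $y'$ is at most $\|M'\|$ times larger. For a small enough error, the products remain at least $1/2$ and the gap remains at most $QN/4$. ∎

### 5.2 Linear Programming Algorithm

*Proof of Theorem 1.* Increase $W$ to a power of two that is at least $N$. Use the variables $z=(y,x,t)$ and the data
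$$M=\begin{pmatrix}0&A&\mathbf 1\\-A^\top&0&\mathbf 1\\-\mathbf 1^\top&-\mathbf 1^\top&0\end{pmatrix},\qquad q=\begin{pmatrix}-b\\c\\2W\end{pmatrix}.$$
Then $z^*=(y^*,x^*,0)$ is a solution in the sense of Section 5.1, and its last slack is at least $W$. For any $z,s\ge0$ with $s=Mz+q$, the identity $z^\top s^*+z^{*\top}s=z^\top s$ gives
$$tW\le z^\top s=c^\top x-b^\top y+2Wt.\tag{5.3}$$

**Initial point.** Set every entry of $x$ and $y$ to the largest power of two not exceeding $W/N$. Take for $t$ a power of two, of size $\mathrm{poly}(W)$, so large that the first $N-1$ slacks lie in $[t/2,3t/2]$. The last slack lies in $[W,2W]$.

Every product $z_is_i$ is then at least $Wt/(4N)$, and their sum is at most $4Wt$. So $z$ is $\mu$-central for the largest power of four $\mu\le Wt/(8N)$.

**Iteration.** Apply Lemma 13 until $Q\mu N\le\epsilon$. This takes $O(\Lambda)$ successful calls. Centrality can be checked exactly, and we repeat any call that fails or exceeds its budget.

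At every central point, $\|x\|_1+\|y\|_1\le2W$, and (5.3) bounds $t$. So all entries of $z$ and $s$ are at most $2^{O(\Lambda)}$. Since $z_is_i\ge2\mu$, they are also at least $2^{-O(\Lambda)}$. Thus the hypotheses of Lemma 13 hold throughout, with constants that do not grow.

**Accuracy.** At the end, (5.3) gives $t\le\epsilon/W$, which yields the two feasibility claims. Moreover
$$b^\top y\le y^\top Ax^*\le\mathrm{OPT}+tW,\qquad c^\top x\ge y^{*\top}Ax\ge\mathrm{OPT}-tW.$$
Combining these with $c^\top x-b^\top y+2Wt\le\epsilon$ yields the two claims on the objective.

**Cost.** With Theorem 3(a), each call takes $\tilde O(NS)$ arithmetic operations. This proves (a).

With Theorem 3(b), each call takes $\tilde O((NSk+N^\omega k^{2-\omega})\Lambda)$ bit operations. Take $k=\lceil N/S^{1/(\omega-1)}\rceil$. This is at most $2N^{1/3}$, because $S\ge N$ and $\omega\le5/2$. Both terms are then $\tilde O(N^2S^{(\omega-2)/(\omega-1)}\Lambda)$, which proves (b). ∎

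### 5.3 Multicommodity Flow

*Proof of Theorem 2.* Delete isolated vertices. Use one variable for each edge and commodity, and one for the value of each commodity. Impose the capacity constraints. For each commodity, write conservation at every vertex other than its sink as two inequalities. This is an instance of (1.1) with $N,S=O(k|E|)$, and it has a polynomially bounded optimal flow.

The dual assigns nonnegative lengths to the edges and a potential to each commodity. The potential is $0$ at the sink, is at least $1$ at the source, and drops along each edge by at most the length of that edge. Truncating all lengths and potentials to $[0,1]$ preserves feasibility and does not increase the cost. So the dual also has a polynomially bounded optimal solution.

Apply Theorem 1. As $\omega$ tends to $9/4$, the exponent $2+(\omega-2)/(\omega-1)$ tends to $11/5$. ∎
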